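\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{tools}{Tools}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Polynomial sharpness and decay of the critical cluster size]{Polynomial sharpness of the phase transition and power law decay of the critical cluster size for percolation on lattices}
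\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider independent percolation on $\ZZ^d$ in any dimension $d\ge2$. We prove that the expected cluster size grows at most like a power of $(p_c-p)^{-1}$, and that the subcritical cluster size distribution decays exponentially at a rate which is at least a power of $p_c-p$. This is a quantitative form of the sharpness theorem of Menshikov, Aizenman \& Barsky and Antunovi\'c \& Veseli\'c. It follows from a power law upper bound on the one-arm probability at $p_c$, which was not known in intermediate dimensions such as $d=3$. The results hold for bond and site percolation on every periodic graph with the symmetries of the cube. The proof transfers the Kozma--Nitzan gluing inequality from single vertices to macroscopic pieces of clusters.
\end{abstract}
\maketitle

\section{Introduction}

Independent percolation has two natural thresholds. At $p_T$ the expected cluster size $\chi(p)$ becomes infinite, and at $p_H$ an infinite cluster appears. Menshikov \cite{Men} and Aizenman \& Barsky \cite{AB} showed that the two coincide on $\ZZ^d$. Antunovi\'c \& Veseli\'c \cite{AV} proved this for all quasi-transitive graphs, and deduced by the method of \cite{AN} that below the common value $p_c$ the cluster size has an exponential tail.

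These theorems give no upper bound on $\chi(p)$, and no lower bound on the rate of decay, as $p$ approaches $p_c$. Both quantities are expected to behave like powers of $p_c-p$. We say that the transition is \emph{polynomially sharp} if they are bounded by such powers. This is known in the plane (see \cite{Gri}), in two-dimensional slabs \cite{NTW}, and in high dimensions \cite{HS}, which for the nearest neighbor bond model means $d\ge11$ \cite{FH}. Hutchcroft proved the corresponding critical estimate for unimodular transitive graphs of exponential growth \cite{HutLoc}, and showed that it implies polynomial sharpness \cite{HutExp}. On $\ZZ^d$ with $3\le d\le10$, the best estimate we are aware of is that of Duminil-Copin, Kozma \& Tassion \cite{DKT}. It bounds the correlation length, and hence $\chi(p)$, by $\exp(C(p_c-p)^{-2})$.

There has been much recent progress at the critical point itself. Kozma \& Nitzan \cite{KN} reduced the absence of an infinite cluster at $p_c$ on $\ZZ^d$ to a conjectured gluing inequality for finite graphs. The inequality was established in 2026, see \cite{Led,OA1,BR,Gou}. Critical bond percolation is now known to have no infinite cluster on any quasi-transitive graph with $p_c<1$ \cite{OA2}. These results do not give a power law. The preprint \cite{Ising} proves one for the three-dimensional Ising model, and records in its Section 10.1 that no such bound is known for percolation in intermediate dimensions.

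We prove a power law at $p_c$, and polynomial sharpness, in all dimensions $d\ge2$. The idea is as follows. Let $\theta_n$ be the probability that the origin is connected to distance $n$. If $\theta_n$ does not decay polynomially, it is almost constant on a long range of scales below some $r$. We show that this forces percolation, however small $\theta_r$ is. The gluing inequality does not do this directly, since it restarts the cluster from a single vertex and thus loses a factor $\theta_r$. Restarting from a typical cluster of radius $t$ would lose only $\theta_r/\theta_t$. The main work is to prove that every long connection, under any boundary condition, contains such typical pieces. We do this by an induction in which $r/t$ is repeatedly replaced by a small power of itself, until it is bounded. After that, the renormalization of \cite{KN,OA1}, which goes back to Grimmett \& Marstrand \cite{GM}, produces an infinite cluster.

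The paper is organized as follows. Section \ref{s-results} contains the results and Section \ref{s-basics} the tools. Sections \ref{s-layers} to \ref{s-completion} treat bond percolation on $\ZZ^d$. In Section \ref{s-layers} we combine many attempts to find a typical piece, in Section \ref{s-step} we carry out the induction step, and in Section \ref{s-completion} we finish the proofs. The last section covers other lattices and the site model.

\section{Notation and results}\label{s-results}

Let $d\ge2$ and let $\mathfrak G$ be the group of signed permutations of the $d$ coordinates. A \emph{symmetric lattice} is an infinite, connected, locally finite graph with the following properties. Its vertex set is a subset of $\mathbb R^d\times\mathsf F$, for a finite set $\mathsf F$, with finitely many vertices above each bounded set. The integer translations and the elements of $\mathfrak G$, acting on the first factor, are automorphisms. Such graphs are quasi-transitive. Examples are $\ZZ^d$, its spread-out versions, its products with finite connected graphs, and the face and body centered cubic lattices.

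We write $\PP_p$ and $\EE_p$ for bond or site percolation with parameter $p$, $p_c$ for its critical value, and $C_x$ for the cluster of $x$. In the next three statements $\Delta\in(1,\infty)$ and $\eps>0$ depend only on $d$. The positive constants $c$ and $C$ depend only on the model.

\begin{theorem}\label{t-main}
For bond or site percolation on a symmetric lattice, all $p\le p_c$, all vertices $x$ and all $n\ge1$,
\[
\PP_p(|C_x|\ge n)\le C\,n^{-1/\Delta}\exp\big(-c\,(p_c-p)^{\Delta}\,n\big).
\]
In particular, $\EE_p|C_x|\le C(p_c-p)^{-(\Delta-1)}$ for $p<p_c$.
\end{theorem}

We derive this from an estimate at the critical point.

\begin{theorem}\label{t-arm}
In the same setting, $\PP_{p_c}(C_x\text{ contains a vertex at distance }n\text{ from }x)\le Cn^{-\eps}$.
\end{theorem}

The critical order parameter $\mathcal M(h)=\EE_{p_c}(1-e^{-h|C_x|})$ is expected to behave like $h^{1/\delta}$, and $\delta\ge2$ is proved in \cite{AB,AV}. We obtain a finite upper bound on this exponent.

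\begin{corollary}\label{c-exp}
We have $\mathcal M(h)\le Ch^{1/\Delta}$ for $h>0$, and $\PP_p(|C_x|=\infty)\le C(p-p_c)^{1/\Delta}$ for $p\ge p_c$.
\end{corollary}

\begin{remark}
Our value of $\Delta$ is very large and certainly not optimal. We expect Theorem \ref{t-main} to hold on every quasi-transitive graph with $p_c<1$, but we do not prove this. Our proof needs the reflection symmetries to steer a cluster in a prescribed direction.
\end{remark}

Until Section \ref{s-extension} we consider bond percolation on $\ZZ^d$. Distances are taken in the maximum norm. We write $B(x,n)$ and $S(x,n)$ for balls and spheres, $B_n$ and $S_n$ if $x=0$, and $A^n=\bigcup_{a\in A}B(a,n)$. An edge is \emph{inside} $U$ if both its ends lie in $U$. The states of these edges are denoted by $\omega_U$, and $C_x^U$ is the cluster of $x$ which they form. Put $\theta_n=\PP_p(0\lr S_n)$. Let $\mu(n)$ be the smallest median of $|C_0^{B_n}|$ given $0\lr S_n$, so that $1\le\mu(n)\le(3n)^d$.

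We call $r$ an \emph{$\eps$-record} if the function
\begin{equation}\label{e-record}
n\mapsto\theta_n\big(n^{d+1}/\mu(n)\big)^{\eps}
\end{equation}
attains its maximum over $\{1,\dots,r\}$ at $r$. For $n\le r$ we have $\theta_n\ge\theta_r$, so a record satisfies
\begin{equation}\label{e-reg}
\mu(r)\le(r/n)^{d+1}\mu(n),\qquad\text{and}\qquad \theta_n\le(r/n)^{(d+1)\eps}\theta_r\ \text{ if }\mu(n)\le\mu(r).
\end{equation}
All our results follow from the next finite size criterion.

\begin{proposition}\label{p-crit}
There are $\eps\in(0,1)$ and $r_0$ with the following property. If $p\ge p_c/2$ and some $r\ge r_0$ is an $\eps$-record, then $\PP_p(|C_0|=\infty)>0$.
\end{proposition}

\section{Basic facts}\label{s-basics}

A \emph{medium} is a measure $\PP$ under which the edges are open independently, with arbitrary probabilities $p_e\in[0,1]$ of which finitely many are nonzero. Conditioning on the states of some edges, or closing them, gives another medium. A \emph{target} is a random subset $T$ of some finite set of vertices, such that the events $\{x\in T\}$ are independent of each other and of the edges. Deterministic finite sets are targets. The letter $o$ denotes a vertex, the \emph{source}.

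Besides the Harris inequality we use the following known results.

\begin{tools}\leavevmode
\begin{itemize}
\item[\upshape a)] \textbf{Gluing inequality} {\upshape(\cite[Proposition 2.1]{OA1}; for graphs see also \cite[Theorem 1]{Gou})}. For independent percolation with arbitrary probabilities on a finite graph or hypergraph, a vertex $o$, and vertex sets $A\neq\emptyset$ and $T$,
\[
\PP(o\lr A,\ o\lr T)\ge\PP(o\lr A)\min_{a\in A}\PP(a\lr T).
\]
\item[\upshape b)] \textbf{Pl\"unnecke inequality} {\upshape(see \cite[Section 6.5]{TV})}. Let $U,\Gamma\subset\ZZ^d$ be finite and nonempty, with $|U+\Gamma|\le\lambda|U|$. Then the $j$-fold sumset $\Gamma+\dots+\Gamma$ has at most $\lambda^j|U|$ elements.
\end{itemize}
\end{tools}

We use a) in the following form. For every medium, target $T$ and finite set $A$,
\begin{equation}\label{e-glue}
\PP(o\lr T)\ge\PP(o\lr A\cup T)\min_{a\in A}\PP(a\lr T),
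\end{equation}
where an empty minimum is $1$. To see this, join a new vertex $g$ to each $x$ with probability $\PP(x\in T)$, and apply a) to the sets $A\cup\{g\}$ and $\{g\}$.

The next lemma combines two standard facts. It says that a sparse random set of variables carries little information.

\begin{lemma}\label{l-sparse}
Let $Y_1,\dots,Y_n$ be independent variables with finitely many values, $\Phi$ a random variable in $[0,1]$, and $H$ an event of positive probability. Let $I$ be independent of all of these, and contain each index independently with probability $\rho$. Write $Y_I=(Y_i)_{i\in I}$. Then for $\delta>0$
\[
\PP\big(\EE[\Phi\mid Y_I]<\EE\Phi-\delta\ \big|\ H\big)\le\rho/\delta^2+\sqrt{\rho\log(1/\PP(H))}.
\]
\end{lemma}

\begin{proof}
Let $\sum_J\Phi_J$ be the orthogonal (Hoeffding) decomposition of $\EE[\Phi\mid Y_1,\dots,Y_n]$. Then $\EE[\Phi\mid Y_I]-\EE\Phi=\sum_{\emptyset\ne J\subset I}\Phi_J$ has second moment $\sum_{J\neq\emptyset}\rho^{|J|}\EE\Phi_J^2\le\rho$. So without the conditioning on $H$ the probability is at most $\rho/\delta^2$.

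Let $D(J)$ be the relative entropy of the law of $Y_J$ given $H$ with respect to its unconditioned law. By the chain rule, $D(J)$ is the sum over $i\in J$ of the mean relative entropy of $Y_i$ given the earlier variables of $J$. By convexity these terms do not decrease if we condition on all earlier variables. Hence $\EE D(I)\le\rho D(\{1,\dots,n\})\le\rho\log(1/\PP(H))$. The inequalities of Pinsker and Jensen give the second term.
\end{proof}

\section{Layers}\label{s-layers}

From now on we fix $p$ and $r$, and put $\vt=\theta_r$. A set $U$ is \emph{fresh} for a medium if $U\subset B_r$ and $p_e=p$ for all edges inside $U$.

\begin{definition}
Let a medium, a source $o$ and an integer $t\ge1$ be given.
\begin{itemize}
\item[a)] A \emph{$t$-array} is a set $X$ of \emph{centers}, at mutual distances larger than $30t$, such that $X^{10t}$ is fresh and does not contain $o$. We call $B(x,t)$, $B(x,2t)$ and $B(x,10t)$ the \emph{core}, the \emph{block} and the \emph{zone} of $x\in X$. Note that $|X|\le(r/t)^d$.
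\item[b)] A \emph{$(t,M)$-system} consists of edge sets $D_0\subset\dots\subset D_M$ and $t$-arrays $X_1,\dots,X_M$, called layers, such that all edges inside $X_j^{10t}$ belong to $D_j\setminus D_{j-1}$. We denote by $V_j$ the event that $o$ is joined to $X_j^{2t}$ by open edges of $D_j$. Given a target $T$, for $a$ in the core of a center $x$ we put
\[
f_a=\one\{a\lr T,\ a\lr S(x,10t)\}.
\]
\end{itemize}
\end{definition}

\begin{lemma}\label{l-layers}
Let $K=31^d$ and $s=30Mt$. Suppose that $A^s$ is fresh and $o\notin A^s$. Then there are sets $D_j$, and for each $j$ a list of $K$ arrays, such that any choice of one array from each list gives a $(t,M)$-system. If $o\lr A$, then for each $j$ the event $V_j$ occurs for at least one array of the list.
\end{lemma}

\begin{proof}
Let $D_j$ consist of the edges which are not inside $A^{30t(M-j)}$. Let $\Sigma_j$ be the set of points at distance $30t(M-j)+15t$ from $A$. A path from $o$ to $A$ reaches $\Sigma_j$ using only edges of $D_j$. Take a maximal subset of $\Sigma_j$ with mutual distances larger than $2t$. Its blocks cover $\Sigma_j$. Each of its points has fewer than $K$ others within distance $30t$, so it splits into $K$ arrays.
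\end{proof}

The next definition expresses that a cluster which comes to a block has some chance to pick up a prescribed kind of local cluster there.

\begin{definition}\label{d-catch}
The scale $t$ is \emph{$(\delta,\kappa)$-catching} if the following holds for every medium, source and $t$-array $X$. Let $R\subset X^t$ be a function of $\omega_{X^{2t}}$ and of auxiliary randomness independent of the edges. If $\PP(o\lr X^{2t})\ge\delta^2$ and
\begin{equation}\label{e-catch}
\EE\big|\{b\in R\cap B(x,t):b\lr S(x,10t)\}\big|\ge\delta^2\vt|B_t|\qquad\text{for all }x\in X,
\end{equation}
then $\PP(o\lr R)\ge\kappa$.
\end{definition}

Given enough layers, the factor $\kappa$ can be removed. The result is a gluing inequality in which local clusters take the place of vertices.

\begin{proposition}\label{p-amp}
Let $t$ be $(\delta,\kappa)$-catching, where $\kappa\le1$, $\delta\le1/10$ and $\log(3(r/t)^d/\delta)\le1/\delta$. Consider a $(t,M)$-system with $M\ge\delta^{-6}/\kappa$, a target $T$, and $\lambda\in[0,1]$. Suppose that for each center $x$ there are events $E_a$, $a\in B(x,t)$, determined by $\omega_{B(x,2t)}$, with
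\[
m_x:=\sum_{a\in B(x,t)}\PP(E_a)\ge\delta\vt|B_t|\qquad\text{and}\qquad\sum_{a\in B(x,t)}\EE(f_a\one_{E_a})\ge\lambda m_x.
\]
Let $\alpha\in(0,1]$, and let $V$ be the event that at least $\alpha M$ of the events $V_j$ occur. Then
\[
\PP(o\lr T)\ge\lambda\,\PP(V\cup\{o\lr T\})-7\delta/\alpha.
\]
\end{proposition}

\begin{proof}
We may assume $\lambda>3\delta$. The variables $Y_j=\omega_{X_j^{2t}}$ are independent. Let $I\subset\{1,\dots,M\}$ be an independent random set of density $\rho=\delta^4$. We will apply \eqref{e-glue} conditionally on $I$ and $Y_I$. Put $I_j=I\cap[1,j)$ and $\cF_j=\sigma(I,\ \omega_e:e\in D_j)$. For $a\in X_j^t$ define
\[
g_a=\EE[f_a\mid Y_{I_j},Y_j],\qquad R_j=\{a\in X_j^t:g_a\ge\lambda-2\delta\}.
\]
Let $H_j$ be the event that $o$ is joined to $R_j$ in $D_j$, and let $H=\bigcup_{j\in I}H_j$.

\emph{Step 1: good centers.} The variable $\Phi_x=m_x^{-1}\sum_{a\in B(x,t)}f_a\one_{E_a}$ has mean at least $\lambda$. For $x\in X_j$ put $\Psi_x=\EE[\Phi_x\mid Y_1,\dots,Y_{j-1}]$. This variable takes values in $[0,1]$, because the events $E_a$ are independent of the earlier layers. Call $x$ \emph{good} if $\EE[\Psi_x\mid Y_{I_j}]\ge\lambda-\delta$.

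On $V_j$ let $x_j$ be the first center of $X_j$, in a fixed order, whose block is reached from $o$ in $D_j$ without using edges inside $X_j^{2t}$. Let $V_j'$ be the event that $V_j$ occurs and $x_j$ is good. The centers with $\PP(x_j=x)<\delta/(3(r/t)^d)$ contribute at most $\delta/3$ to $\PP(V_j)$. For the other centers, Lemma \ref{l-sparse} bounds the probability that $x$ is not good, given $x_j=x$, by $\delta^2+\delta^{3/2}\le2\delta/3$. Hence
\begin{equation}\label{e-good}
\PP(V_j\setminus V_j')\le\delta.
\end{equation}

\emph{Step 2: one layer.} Condition on $\cF_{j-1}$. This determines the good centers of $X_j$ and makes $R_j$ a function of $Y_j$. It does not change the law of the zones of $X_j$. For $a\in B(x,t)$ we have
\[
g_a\le\PP(a\lr S(x,10t)\mid Y_j),\qquad g_a\one_{\{a\in R_j\}}\ge(g_a-\lambda+2\delta)\one_{E_a}.
\]
So for a good center $x$, the expected number of $a\in R_j\cap B(x,t)$ with $a\lr S(x,10t)$ is at least $(\lambda-\delta)m_x-(\lambda-2\delta)m_x\ge\delta^2\vt|B_t|$.

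Close the edges outside $D_j$. Close also the edges inside the blocks of the centers of $X_j$ which are not good, and regard their original states as auxiliary randomness. Definition \ref{d-catch}, applied to the array of good centers, gives
\begin{equation}\label{e-layer}
\PP(H_j\mid\cF_{j-1})\ge\kappa\big(\PP(V_j'\mid\cF_{j-1})-\delta^2\big).
\end{equation}

\emph{Step 3: all layers.} Integrate \eqref{e-layer} over the event that $j\in I$ and no $H_i$ with $i\in I_j$ occurs, and sum over $j$. On the left we get probabilities of disjoint events, so
\[
1/\kappa\ge\sum_j\PP(j\in I,\ V_j'\setminus H)-\rho M\delta^2.
\]
The event in \eqref{e-good} is independent of $\{j\in I\}$. The variable $\sum_j(\one_{\{j\in I\}}-\rho)\one_{V_j}$ has second moment at most $\rho M$. Therefore
\[
\alpha\,\PP(V\setminus H)\le\frac1M\sum_j\PP(V_j\setminus H)\le\frac1{\kappa\rho M}+\delta^2+\delta+\frac1{\sqrt{\rho M}}\le3\delta.
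\]

\emph{Step 4: gluing.} Let $A^*$ be the set of points $a$ of the cores with $\EE[f_a\mid Y_I]\ge\lambda-3\delta$. On $H$, select the first $j\in I$ for which $H_j$ occurs, and the first $a\in R_j$ joined to $o$ in $D_j$. The event that a given pair $(j,a)$ is selected depends only on $I\cap[1,j]$ and on the edges of $D_j$.

Given these data, the later variables $Y_i$ and the rest of $I$ have their original law. Apply Lemma \ref{l-sparse}, with trivial conditioning, to $\EE[f_a\mid Y_{I_j},Y_j,\dots,Y_M]$ as a function of $Y_{j+1},\dots,Y_M$. Its mean is $g_a\ge\lambda-2\delta$, so $a\notin A^*$ has conditional probability at most $\rho/\delta^2\le\delta$. Thus $\PP(H,\ o\nlr A^*)\le\delta$.

Given $I$ and $Y_I$ we have a medium in which $A^*$ is deterministic. By \eqref{e-glue},
\[
\PP(o\lr T)\ge(\lambda-3\delta)\PP(o\lr A^*\cup T)\ge\lambda\PP(V\cup\{o\lr T\})-3\delta/\alpha-4\delta.\qedhere
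\]
\end{proof}

\section{The induction step}\label{s-step}

The constants are chosen in the following order, and depend only on $d$. First comes an integer $N\ge140$, fixed in the proof of Proposition \ref{p-catch}. Next we take an integer $k>2d$ with
\begin{equation}\label{e-k}
6dN^2\big(1-\tfrac1{2d}\big)^{k-2d}\le\tfrac12,
\end{equation}
and put $\gamma=1/(2kN)$. Then $\zeta_0>0$ is taken small in terms of $d,N,k$; we use its smallness without further comment. Finally we take $\eps\le\gamma/(12N(d+1))$, subject to one more condition in Section \ref{s-completion}. We assume that $r$ is an $\eps$-record.

\begin{definition}
A pair $(t,M)$ is \emph{$\eta$-conducting} if the following holds for every medium, source, target and $(t,M)$-system, and all $q,\pi\in[\eta,1]$. If $\sum_{a\in B(x,t)}\EE f_a\ge q\vt|B_t|$ for all centers $x$, and $\PP(V_j)\ge\pi$ for all $j$, then
\[
\PP(o\lr T)\ge\eta^\gamma q\pi.
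\]
We say that $\cP(\eta)$ holds if there are $\eta$-conducting pairs $(t_1,M_1)$ and $(t_2,M_2)$ with
\[
t_1\ge\eta^{6N}r,\qquad 30(k+3)M_1t_1\le t_2,\qquad M_2t_2\le\eta^Nr,\qquad\theta_{t_1}\le\eta^{-\gamma}\vt.
\]
\end{definition}

\emph{For the rest of this section we assume that $\zeta\le\zeta_0$ and that $\cP(\eta)$ holds with $\eta=\zeta^N$.} Our aim is $\cP(\zeta)$. Put $s=30M_1t_1$. Then $(k+3)s\le t_2$, $\eta^\gamma=\zeta^{1/(2k)}$, and
\begin{equation}\label{e-theta}
\vt\le\theta_n\le\vt/\zeta\qquad\text{for }t_1\le n\le r.
\end{equation}

\begin{lemma}\label{l-low}
Let $A^s$ be fresh, $o\notin A^s$, and $q\in[\eta,1]$. If $\PP(a\lr T,\ a\lr S(a,s))\ge q\vt$ for all $a\in A^s$, then
\[
\PP(o\lr T)\ge\zeta^{1/k}q\,\PP(o\lr A)-\eta.
\]
\end{lemma}

\begin{proof}
If $\PP(o\lr A)<K\eta$, the right hand side is negative. Otherwise Lemma \ref{l-layers} gives a $(t_1,M_1)$-system in $A^s$ with $\PP(V_j)\ge\PP(o\lr A)/K\ge\eta$ for all $j$. Since $s\ge11t_1$, we have $\EE f_a\ge q\vt$. The claim follows because $\eta^\gamma/K\ge\zeta^{1/k}$.
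\end{proof}

The first consequence is that a cluster can be steered close to any set of positive density.

\begin{lemma}\label{l-spread}
Let $\ell\ge t_2$ be an integer and $\eta/\zeta^2\le w\le1$. Let $Z^{5d\ell}$ be fresh and $o\notin Z^{5d\ell}$. If $|W\cap B(z,\ell)|\ge w\ell^d$ for all $z\in Z$, then
\[
\PP(o\lr W^{(k+2)s})\ge\zeta^2(\zeta^2w)^{2d}\,\PP(o\lr Z)-k\eta.
\]
\end{lemma}

\begin{proof}
We may assume $W\subset Z^\ell$. Put $n=\lfloor\ell/k\rfloor\ge s$ and
\[
(n_i,\beta_i)=(\ell,\zeta^2w)\ \text{ for }0\le i<2d,\qquad(n_i,\beta_i)=\big(n,\tfrac1{2|\mathfrak G|}\big)\ \text{ for }2d\le i<k.
\]
Let $\Gamma_m$ have the law of $C_0^{B_m}$ under $\PP_p(\,\cdot\mid0\lr S_m)$, and let $\hat\Gamma_m=\bigcup_{g\in\mathfrak G}g\Gamma_m$. For $|j|\le m$, the set $\hat\Gamma_m$ contains a point whose $i$-th coordinate is $j$. It also contains the point obtained by negating all its other coordinates, and the two add up to $2je_i$. Hence
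\begin{equation}\label{e-sum}
\text{the $2d$-fold sumset of $\hat\Gamma_m$ contains }B_{2m}\cap2\ZZ^d.
\end{equation}
Define $A_0=W^1$, and let $A_{i+1}$ be the set of $a$ for which $a+\Gamma_{n_i}$ meets $A_i$ with probability at least $\beta_i$. We claim that $Z\subset A_k^s$.

Suppose that $z\in Z$ and that $U_k:=B(z,s)$ misses $A_k$. Define $U_i=U_{i+1}^{n_i}\setminus A_i$ for $i<k$. The law of $\Gamma_m$ is invariant under $\mathfrak G$. So for $u\in U_{i+1}$, the inclusion $u+\hat\Gamma_{n_i}\subset U_i$ fails with probability at most $|\mathfrak G|\beta_i$.

For $i\ge2d$ there are therefore a realization of $\hat\Gamma_n$ and a set $U\subset U_{i+1}$ with $|U|\ge|U_{i+1}|/2$ and $U+\hat\Gamma_n\subset U_i$. By \eqref{e-sum} and the Pl\"unnecke inequality, $|B_n|\le(|U_i|/|U|)^{2d}|U|$. Thus $y_i=|U_i|/|B_n|$ satisfies $y_i\ge\frac12y_{i+1}^{1-1/(2d)}$. Since $y_k\ge(s/r)^d\ge\zeta^{6dN^2}$, condition \eqref{e-k} gives $y_{2d}\ge4^{-d}\zeta^{1/2}$. We conclude that
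\[
|U_{2d}|\ge\zeta\ell^d,\qquad U_{2d}\subset B(z,\ell).
\]

In this paragraph $C$ depends only on $d$. All the sets $U_i$ have at most $C\ell^d$ points. So some realization of $\hat\Gamma_\ell$ satisfies
\[
\sum_{i<2d}|\{u\in U_{i+1}:u+\hat\Gamma_\ell\not\subset U_i\}|\le C\zeta^2w\ell^d.
\]
Write $v\in B_{2\ell}\cap2\ZZ^d$ as a sum of $2d$ points of $\hat\Gamma_\ell$, and add them one at a time. We see that $u+v\in U_0$ for all but $C\zeta^2w\ell^d$ points $u\in U_{2d}$. Since $U_0$ misses $A_0$,
\[
\sum_{v\in B_{2\ell}\cap2\ZZ^d}|(U_{2d}+v)\cap A_0|\le C\zeta^2w\ell^{2d}.
\]
On the other hand, each class modulo $2\ZZ^d$ contains at least $3^{-d}w\ell^d$ points of $A_0\cap B(z,\ell+1)$. So the sum is at least $3^{-d}w\ell^d|U_{2d}|\ge3^{-d}\zeta w\ell^{2d}$. This contradiction proves the claim.

Now apply Lemma \ref{l-low} for $i=k-1,\dots,0$, with $A=A_{i+1}^{(k-i)s}$, $T=A_i^{(k-i+1)s}$ and $q=\beta_i$. To check its hypothesis, write $a\in A^s$ as $a'+v$ with $a'\in A_{i+1}$ and $|v|\le(k-i+1)s$. The box $B(a,n_i)$ lies in $Z^{5d\ell}$. With probability at least $\beta_i\theta_{n_i}\ge\beta_i\vt$, the cluster of $a$ in this box reaches its boundary and meets $A_i+v\subset T$. Combining the $k$ inequalities proves the lemma.
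\end{proof}

The second consequence is that every long connection carries mass. We measure mass by a random set of marked vertices, as in \cite{AB}.

\begin{lemma}\label{l-mass}
Let $\ell\ge s$.
\begin{itemize}
\item[\upshape a)] Let $m\ge1$ be an integer with $\PP_p(0\lr S_\ell,\ |C_0^{B_\ell}|\ge m)\ge\zeta^{11}\vt$. If $u+7\zeta^{-30}\ell\le v\le r$ and $b\in B_u$, then
\[
\PP_p\big(b\lr S_v,\ |C_b^{B_v}\setminus B_u|<m\ \big|\ \omega_{B_u}\big)\le\zeta^{17}.
\]
\item[\upshape b)] If $\zeta^{-31}\ell/9\le n\le r$, then $\PP_p(0\lr S_\ell,\ |C_0^{B_\ell}|>\mu(n))<\zeta^{11}\vt$. In particular $\mu(\ell)\le\mu(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Work conditionally on $\omega_{B_u}$, and mark each vertex independently with probability $1/m$. Put $u_i=u+6i\ell$. For $1\le i\le\lceil\zeta^{-30}\rceil$ let $T_i$ be the set of marked vertices of $B_{u_i}\setminus B_{u_{i-1}}$, and let $H_i$ be the event that $b\lr T_i$ in $B_{u_i}$.

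Condition on the edges and marks in $B_{u_{i-1}}$, and close the edges which are not inside $B_{u_i}$. A set of $m$ vertices contains a mark with probability at least $1/2$. So Lemma \ref{l-low} applies with $A=S_{u_i-3\ell}$ and $q=\zeta^{11}/2$. It shows that the conditional probability of $H_i$ is at least $\zeta^{12}$ times that of $\{b\lr S_v\}$, minus $\eta$. Summing over the first $i$ for which $H_i$ occurs, we get
\[
\PP(b\lr S_v,\text{ no }H_i\text{ occurs})\le\zeta^{-12}(\zeta^{30}+\eta)\le2\zeta^{18}.
\]
A set of fewer than $m$ vertices contains no mark with probability at least $1/e$. This proves a).

b) If the inequality fails, apply a) with $m=\mu(n)+1$, $b=0$, $u=\lfloor n/2\rfloor$ and $v=n$. By \eqref{e-theta} this gives $\theta_n/2\le\zeta^{17}\theta_u\le\zeta^{16}\vt$, which is false.
\end{proof}

Put $L=\lceil\zeta^{-31}\rceil$.

\begin{lemma}\label{l-scale}
Each of the intervals $[\zeta^{6N}r,\zeta^{5N}r]$ and $[\zeta^{3N}r,\zeta^{2N}r]$ contains a multiple $t$ of $L$, with $t/L\ge s$, such that
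\begin{equation}\label{e-scale}
\mu(Lt)\le\zeta^{-840(d+1)}\mu(t/L),\qquad\theta_t\le\zeta^{-6N(d+1)\eps}\vt.
\end{equation}
\end{lemma}

\begin{proof}
Let $n_0$ be the first integer of the interval, so that $n_0\ge s$. Put $J=\lfloor N/70\rfloor\ge N/140$. The numbers $n_i=L^{2i}n_0$, $i\le J$, lie in the interval. By Lemma \ref{l-mass} b) and \eqref{e-reg},
\[
\mu(n_J)\le\mu(r)\le\zeta^{-6N(d+1)}\mu(n_0).
\]
So $\mu(n_{i+1})\le\zeta^{-840(d+1)}\mu(n_i)$ for some $i<J$. Take $t=Ln_i$. Lemma \ref{l-mass} b) also gives $\mu(t)\le\mu(r)$, and the second bound follows from \eqref{e-reg}.
\end{proof}

We come to the central step. The gluing inequality deals only with connections to a target, whereas membership in the set $R$ of Definition \ref{d-catch} can be any local property. We therefore condition on the blocks, which turns $R$ into a target, and connect to it from outside.

\begin{proposition}\label{p-catch}
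The scales $t$ of Lemma \ref{l-scale} are $(\zeta^5,\zeta^{N/2})$-catching.
\end{proposition}

\begin{proof}
We write $y\succ z$ if $y\ge\zeta^Cz$, where the exponent $C$ depends only on $d$, \emph{and not on $N$ or $k$}. The number of exponents arising below is bounded in terms of $d$. We choose $N\ge140$ larger than $2C+2$ for all of them. Then every quantity which we show to be $\succ1$ is much larger than $\eta/\zeta^2$ and $k\eta$. So the thresholds in Lemmas \ref{l-low} and \ref{l-spread} are met, and their error terms can be absorbed. Note also that $M_2t_2\le\zeta^{N^2}r\le\eta t$.

Let $X$ and $R$ be as in Definition \ref{d-catch}, with $\delta^2=\zeta^{10}$.

\emph{Step 1: many points outside the blocks are joined to $R$.} Fix $x\in X$ and put $O_x=B(x,7t)\setminus B(x,5t)$. Call $b\in B(x,t)$ \emph{regular} if its cluster in $B(x,7t)$ has at least $\mu(t/L)$ points in $O_x$, and at most $\mu(Lt)$ points in total.

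By Lemma \ref{l-mass} a) with $\ell=t/L$, the probability that $b\lr S(x,10t)$ and the first condition fails is at most $\zeta^{17}\theta_{4t}\le\zeta^{16}\vt$. For the second condition, Lemma \ref{l-mass} b) with $\ell=9t$ and $n=Lt$ gives the bound $\zeta^{11}\vt$. By \eqref{e-catch}, the expected number of regular points of $R\cap B(x,t)$ is at least $\zeta^{10}\vt|B_t|/2$. Counting cluster by cluster and using \eqref{e-scale}, we obtain
\begin{equation}\label{e-transport}
\EE|\{a\in O_x:a\lr R\}|\ge\frac{\mu(t/L)}{\mu(Lt)}\cdot\frac{\zeta^{10}\vt|B_t|}2\succ\vt t^d.
\end{equation}

\emph{Step 2: conditioning on the blocks.} Let $\mathcal T$ consist of $\omega_{X^{2t}}$ and the auxiliary randomness, and put $\psi(a)=\PP(a\lr R\mid\mathcal T)$. For $a\in O_x$ we have $\psi(a)\le\theta_t\le\vt/\zeta$. Call $x$ \emph{rich} if $\sum_{a\in O_x}\psi(a)$ is at least half its expectation. By \eqref{e-transport}, each $x$ is rich with probability $\succ1$.

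If $o\lr X^{2t}$, consider the first center whose block is reached without using edges inside $X^{2t}$. It is independent of $\mathcal T$. Hence $\pi_0:=\PP(o\text{ is joined to the block of a rich center}\mid\mathcal T)$ has mean $\succ1$. It follows that $\pi_0\succ1$ with probability $\succ1$.

Fix such a value of $\mathcal T$, and let $\PP$ now denote the conditioned medium. It suffices to show that $\PP(o\lr R)\succ1$. From here on $x$ ranges over the rich centers.

\emph{Step 3: a $(t_2,M_2)$-system.} Consider the function
\[
y\mapsto|B_{t_2}|^{-1}\sum_{a\in B(y,t_2)\cap O_x}\psi(a).
\]
It is supported on $O_x^{t_2}$, it is at most $\vt/\zeta$, and its sum is $\succ\vt t^d$. So it is $\succ\vt$ at $\succ t^d$ points, which we call \emph{useful}. Hence there are $\succ t$ integers $u\in[5t-t_2,7t+t_2]$ for which some face of $S(x,u)$ contains $\succ t^{d-1}$ useful points.

Since $M_2t_2\le\eta t$, we can choose among them radii $u_{1,x}>\dots>u_{M_2,x}$ with gaps larger than $30t_2$. On the face belonging to $u_{j,x}$ choose a set $X_{j,x}$ of $\succ(t/t_2)^{d-1}$ useful points, at mutual distances larger than $30t_2$. Put $X_j=\bigcup_xX_{j,x}$. Let $D_j$ consist of the edges not inside $\bigcup_xB(x,u_{j,x}-15t_2)$, and $D_0$ of those not inside $\bigcup_xB(x,8t)$.

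This is a $(t_2,M_2)$-system. Its zones miss the target $R$, so $\sum_{a\in B(y,t_2)}\EE f_a\succ\vt|B_{t_2}|$ for each of its centers $y$. The pair $(t_2,M_2)$ is $\eta$-conducting. It therefore remains to show that $\PP(V_j)\succ1$ for every $j$.

\emph{Step 4: reaching a layer.} Fix $j$ and close the edges outside $D_j$. Put
\[
Q_x=\{a:u_{j,x}+t/2\le|a-x|\le9t\},\qquad Q=\bigcup_xQ_x.
\]
The set $Q^{t/3}$ is fresh and does not contain $o$. Stopping a path when it first enters $Q$, we see that $\PP(o\lr Q)\ge\pi_0$.

For a given $x$ write $u=u_{j,x}$, and use coordinates in which $x=0$ and $X_{j,x}$ lies in the hyperplane $\{y_1=u\}$. Let $F_x$ be the set of points of this hyperplane within distance $t_2$ of $X_{j,x}$. Then $|F_x|\succ t^{d-1}$. If $a_1=u+n$ with $t/2\le n\le t$, put
\[
\phi(a)=\PP_p(a\lr F_x\text{ in }B(a,n)).
\]
This function is supported in $Q_x$ and is at most $\vt/\zeta$. With probability at least $\vt/(2d)$ the origin is joined in $B_n$ to some point $v$ with $v_1=-n$. For the first such $v$ we have $\phi(a)\ge\PP_p(a+v\in F_x)$. Hence $\sum_{a:a_1=u+n}\phi(a)\ge|F_x|\vt/(2d)$. Summing over $n$, we find a set $W_x\subset Q_x$ of $\succ t^d$ points on which $\phi\succ\vt$.

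Let $\ell=\lfloor t/(20d)\rfloor$, and choose $z_x\in Q_x$ with $|W_x\cap B(z_x,\ell/2)|\succ\ell^d$. Let $Z_0$ be the set of the points $z_x$, and put $Z_{i+1}=Q\cap Z_i^{\ell/4}$. Each $Q_x$ is a cubical annulus of thickness at least $t$, and $d\ge2$. So $Z_i=Q$ for some $i$ bounded in terms of $d$.

Lemma \ref{l-spread}, with $Z=Z_{i+1}^{\ell/2}$, $W=Z_i^{\ell/4}$ and $w=4^{-d}$, shows that $\PP(o\lr Z_{i+1}^{\ell/2})\succ1$ implies $\PP(o\lr Z_i^{\ell/2})\succ1$. Hence $\PP(o\lr Z_0^{\ell/2})\succ1$. One more application, with $Z=Z_0^{\ell/2}$ and $W=\bigcup_xW_x$, gives $\PP(o\lr W^{(k+2)s})\succ1$.

Finally apply Lemma \ref{l-low} with $A=W^{(k+2)s}$ and $T=X_j^{2t_2}$. A point $a\in A^s$ has the form $a'+v$ with $a'\in W_x$, $a'_1=u+n$ and $|v|\le t_2$. The box $B(a,n)$ lies in the zone of $x$ and in $\{y_1\ge u-t_2\}$, so it is fresh. In this box $a$ is joined to $F_x+v\subset T$ with probability $\phi(a')\succ\vt$, and such a connection reaches $S(a,s)$. Thus $\PP(V_j)\succ1$.
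\end{proof}

\begin{proposition}\label{p-step}
$\cP(\zeta)$ holds.
\end{proposition}

\begin{proof}
Let $t$ be one of the two scales of Lemma \ref{l-scale}. By Proposition \ref{p-catch}, we can use Proposition \ref{p-amp} with
\begin{equation}\label{e-par}
\delta=\zeta^5,\qquad\kappa=\zeta^{N/2},\qquad M=\lfloor\zeta^{-N}\rfloor.
\end{equation}
By \eqref{e-scale} and the choice of $\eps$, we have $\theta_t\le\zeta^{-\gamma/2}\vt$.

To see that $(t,M)$ is $\zeta$-conducting, take $E_a=\{a\lr S(a,t)\}$, so that $f_a\le\one_{E_a}$ and $m_x=\theta_t|B_t|$. Take $\lambda=q\vt/\theta_t$ and $\alpha=\pi/2$. Since $\PP(V_j)\ge\pi$ for all $j$, we have $\PP(V)\ge\pi/2$. Thus, for $q,\pi\ge\zeta$,
\[
\PP(o\lr T)\ge\tfrac12\zeta^{\gamma/2}q\pi-14\zeta^4\ge\zeta^\gamma q\pi.
\]
The inequalities between the scales required in $\cP(\zeta)$ follow from the positions of the two intervals in Lemma \ref{l-scale}.
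\end{proof}

\section{Completion of the proofs}\label{s-completion}

The induction starts from the gluing inequality itself.

\begin{lemma}\label{l-start}
If $p\ge p_c/2$ and the record $r$ is large enough, then $\cP(r^{-1/(2N)})$ holds.
\end{lemma}

\begin{proof}
Take $\eta=r^{-1/(2N)}$, $t_1=1$, $t_2=30(k+3)t_1$ and $M_1=M_2=1$. Comparing \eqref{e-record} at $1$ and at $r$ gives $\vt\ge p3^{-d}r^{-(d+1)\eps}$. So $p^{3dt_2}\vt\ge\eta^\gamma$ for large $r$, and the four inequalities in $\cP(\eta)$ hold.

Let $t\in\{t_1,t_2\}$, and suppose that the hypotheses in the definition of a conducting pair hold. Each core contains a point $a$ with $\PP(a\lr T)\ge q\vt$. By the Harris inequality, $\PP(b\lr T)\ge p^{3dt}q\vt$ for all $b\in X_1^{2t}$. Now \eqref{e-glue} gives $\PP(o\lr T)\ge\eta^\gamma q\pi$.
\end{proof}

In the next proof, the use of quarter-faces and the exploration follow \cite[Section 4]{KN} and \cite{OA1}. There the seeds are fully open boxes of fixed size. Here they are local clusters of radius comparable to $r$.

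\begin{proof}[Proof of Proposition \ref{p-crit}]
Take $r_0$ so large that Lemma \ref{l-start} applies and $r_0^{-1/(2N)}\le\zeta_0^N$. Apply Proposition \ref{p-step} as often as possible. The last application has $\zeta\in(\zeta_0^N,\zeta_0]$. It provides a scale $t\le\zeta^{2N}r$ which satisfies \eqref{e-scale}, and to which Proposition \ref{p-amp} applies with the parameters \eqref{e-par}. Put $s=30Mt\le30\zeta^Nr$ and $\ell=\lfloor r/20\rfloor$.

Let $J=d2^d$. Our last condition on $\eps$ is $\zeta_0^{6N^2(d+1)\eps}\ge1-\zeta_0^{NJ}/2$. It gives $\vt/\theta_t\ge1-\zeta^J/2$.

\emph{Step 1: seeds.} Let $t<n\le r$. A \emph{quarter-face} of $B_n$ is one of the $J$ images under $\mathfrak G$ of the set $\{y:y_1=n,\ 0\le y_i\le n\text{ for }i>1\}$. By the Markov inequality, the event that $0\lr S_t$ and $\PP_p(0\nlr S_n\mid\omega_{B_t})\le\zeta^J$ has probability at least $\theta_t/2$. On this event the Harris inequality, applied to the edges not inside $B_t$, shows that for some quarter-face $F$
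\begin{equation}\label{e-seed}
\PP_p(0\lr F\text{ in }B_n\mid\omega_{B_t})\ge1-\zeta.
\end{equation}
By symmetry, for each fixed $F$ the event \eqref{e-seed} has probability at least $\vt/(2J)$. A connection from $B_t$ to $F$ does not depend on $\omega_{B_t}$, so we also get
\begin{equation}\label{e-face}
\PP_p(B_t\lr F\text{ in }B_n)\ge1-\zeta.
\end{equation}

\emph{Step 2: one move.} Let $A^{s+\ell}$ be fresh and $o\notin A^s$. Suppose that for each $a\in A^s$ there is a quarter-face $F$ of $B_\ell$ with $a+F\subset T$. We claim that
\begin{equation}\label{e-move}
\PP(o\lr A,\ o\nlr T)\le2\zeta.
\end{equation}
In Lemma \ref{l-layers}, choose the arrays independently and uniformly from their lists. On $\{o\lr A\}$, the number of events $V_j$ which occur dominates a binomial variable with parameters $M$ and $1/K$. So for some fixed choice, and $\alpha=1/(2K)$, we have $\PP(\{o\lr A\}\setminus V)\le4K/M\le\delta$. Let $E_a$ be the translate by $a$ of the event \eqref{e-seed}, for the quarter-face belonging to $a$. Proposition \ref{p-amp} with $\lambda=1-\zeta$ bounds the left side of \eqref{e-move} by $\zeta+(14K+1)\delta\le2\zeta$.

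\emph{Step 3: steering.} Regard $\ZZ^2$ as a coordinate plane of $\ZZ^d$, and put $\Lambda_v=B(10\ell v,3\ell/2)$ for $v\in\ZZ^2$. Let $v,w$ be neighbors in $\ZZ^2$. Suppose that the $3\ell$-neighborhood of the segment from $10\ell v$ to $10\ell w$ does not contain $o$, and that $p_e=p$ inside it. We claim that
\begin{equation}\label{e-steer}
\PP(o\lr\Lambda_v,\ o\nlr\Lambda_w)\le2(d+10)\zeta=:\xi^2.
\end{equation}
We may assume $v=0$ and $w=e_1$. Put $A_i=B(i\ell e_1,3\ell/2+is)$ for $0\le i\le10$. For $1\le i\le d$ put
\[
A_{10+i}=10\ell e_1+\{y:|y_j|\le\ell+is\text{ for }j\le i,\ \ |y_j|\le3\ell/2+(10+i)s\text{ for }j>i\}.
\]
Then $A_0=\Lambda_0$ and $A_{10+d}\subset\Lambda_{e_1}$. Each pair $A=A_{i-1}$, $T=A_i$ satisfies the assumption of Step 2. For $i\le10$, take the quarter-face in direction $e_1$ whose other coordinates point from $a$ towards the first axis. For $i>10$, take the quarter-face orthogonal to $e_{i-10}$ all of whose coordinates point from $a$ towards $10\ell e_1$. Summing \eqref{e-move} gives \eqref{e-steer}.

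\emph{Step 4: exploration.} The \emph{cell} of $v\in\ZZ^2$ consists of the edges whose lexicographically first end lies in $10\ell v+(-5\ell,5\ell]^d$. To \emph{examine} $v$ is to reveal its cell. Condition $\PP_p$ on the event that all edges inside $B_{7\ell-1}$ are open. Take $o=0$ and examine the site $0$.

Call an unexamined site $w$ \emph{promising} if, given the revealed edges, $o$ is joined to $\Lambda_w$ within the revealed cells and the cell of $w$ with probability at least $1-\xi$. This property persists when other cells are revealed. The site $e_1$ is promising, by \eqref{e-face} applied in $B(10\ell e_1,4\ell)$.

Now examine $e_1$, and afterwards, as long as possible, an unexamined neighbor of a successful site. Here $v\ne0$ is \emph{successful} if, just after its examination, $o$ is joined to $\Lambda_v$ in the revealed cells and all unexamined neighbors of $v$ are promising.

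Each such $v$ is promising when we examine it. So, given the past, the first requirement fails with probability at most $\xi$. For an unexamined neighbor $w$, apply \eqref{e-steer} to the medium in which the revealed edges are frozen, the cells of $v$ and $w$ are random, and all other edges are closed. By the Markov inequality, the probability that the first requirement holds and $w$ is not promising is at most $\xi$.

Thus each examination succeeds with conditional probability at least $1-5\xi$, which exceeds the site percolation threshold of $\ZZ^2$. By the usual sequential coupling \cite[Lemma 1]{GM}, the successful sites dominate the cluster of $e_1$ in supercritical site percolation on $\ZZ^2\setminus\{0\}$. So $C_0$ is infinite with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-arm}]
Let $p_c/2\le p<p_c$ and $n\ge1$. A maximizer of \eqref{e-record} over $\{1,\dots,n\}$ is a record, so it is smaller than $r_0$ by Proposition \ref{p-crit}. Since $1\le\mu(m)\le(3m)^d$ for all $m$, this gives $\theta_n(3^{-d}n)^\eps\le r_0^{(d+1)\eps}$. The probability $\theta_n$ is continuous in $p$, so the same bound holds at $p_c$.
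\end{proof}

The passage from the critical to the subcritical estimate is due to Hutchcroft \cite{HutExp}. We reproduce the short argument of Vanneuville \cite{Van}, since we need it again in Section \ref{s-extension}.

\begin{proof}[Proof of Corollary \ref{c-exp} and Theorem \ref{t-main}]
Put $\Delta=d/\eps$. A cluster with $n\ge2$ vertices reaches distance $cn^{1/d}$, so $\PP_{p_c}(|C_0|\ge n)\le Cn^{-1/\Delta}$. Summation gives $\mathcal M(h)\le Ch^{1/\Delta}$. For $p>p_c$ we have $\PP_p(0\lr S_n)\le(p/p_c)^{Cn^d}\PP_{p_c}(0\lr S_n)$. Taking $n=\lceil(p-p_c)^{-1/d}\rceil$ completes the proof of the corollary.

Let $p<p_c$. Choose $h=c(p_c-p)^\Delta$, with $c$ so small that $2\mathcal M(h)\le1-p/p_c$. Mark each vertex independently with probability $1-e^{-h}$, and let $H$ be the event that $C_0$ contains no mark. Explore $C_0$ edge by edge under $\PP_{p_c}(\,\cdot\mid H)$, without looking at the marks.

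Let $e$ be the next edge, and consider connections through the other unrevealed edges. If $e$ is closed, $H$ says that the cluster found so far is not connected to a mark. If $e$ is open, $H$ says in addition that the ends of $e$ are not. Both events are decreasing, and the second has probability at least $1-2\mathcal M(h)$. By the Harris inequality, $e$ is open with conditional probability at least $p_c(1-2\mathcal M(h))\ge p$. So the explored cluster dominates the cluster under $\PP_p$, and
\[
\PP_p(|C_0|\ge n)\le\PP_{p_c}(|C_0|\ge n\mid H)\le2e^{-hn}\,\PP_{p_c}(|C_0|\ge n).
\]
Summing over $n$ gives the bound on $\EE_p|C_0|$.
\end{proof}

\section{Extension to symmetric lattices and the site model}\label{s-extension}

We first rewrite both models as percolation on a hypergraph, in which an open hyperedge joins all its elements. In the bond model, the points are the vertices and the hyperedges are the edges. In the site model we use the incidence construction described in \cite{OA1}. The points are the vertices and the edges, each edge being placed at its midpoint. The hyperedge of a vertex $v$ consists of $v$ and the edges at $v$, and it is open if $v$ is open.

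Fix an integer $L_0$ larger than the diameter in $\mathbb R^d$ of every hyperedge. A \emph{node above $x\in\ZZ^d$} is a pair $(v,x)$, where $v$ is a point within distance $L_0/2$ of $L_0x$. Replace each hyperedge by the set of all nodes of its points. Join the nodes of each single point by an additional hyperedge which is always open. The new model has the same $p_c$, and its clusters contain copies of the original ones. It has the following properties.
\begin{itemize}
\item[(i)] There is a fixed number $\nu$ of nodes above each $x$, and the law is invariant under translations and under $\mathfrak G$.
\item[(ii)] Each hyperedge lies above a set of diameter at most $1$.
\item[(iii)] There is $R_0\ge1$ such that any two nodes above $B(x,1)$ are joined by a chain of hyperedges above $B(x,R_0)$.
\end{itemize}

Sections \ref{s-results} to \ref{s-completion} are now read with hyperedges in place of edges. A hyperedge is inside $U$ if all its nodes lie above $U$. In a fresh set the hyperedges have their original probabilities. A connection to a subset of $\ZZ^d$ is a connection to a node above it. Sources and marks are nodes. The objects $f_a$, $g_a$, $E_a$ are indexed by nodes, the sets $R$, $R_j$, $A^*$ consist of nodes, and the size of a cluster is its number of nodes.

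Every probability or expectation attached to a starting position $a\in\ZZ^d$ is averaged over the $\nu$ nodes above $a$. This concerns $\theta_n$, $\psi$, $\phi$, the hypothesis of Lemma \ref{l-low}, the probabilities at the origin in Lemma \ref{l-mass}, and the probability of the event \eqref{e-seed}. Likewise $\mu(n)$ and $\Gamma_m$ refer to the cluster of a uniform node above $0$, with $\Gamma_m$ projected to $\ZZ^d$. Accordingly, sums over the nodes of a core, and the counts in \eqref{e-catch} and \eqref{e-transport}, are divided by $\nu$. Averaged bounds suffice throughout, because Proposition \ref{p-amp} and the definitions of catching and conducting involve only sums over whole cores.

The gluing and Harris inequalities hold for hypergraphs, and (i) supplies all the symmetry we used. By (ii), paths have the three properties on which the geometric arguments rest. Their position changes by at most $1$ in each step. A path stopped on first entering $U$ uses no hyperedge inside $U$. A path from the interior of a box, stopped at its boundary, uses only hyperedges inside the box. The proofs therefore apply with the following changes.
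\begin{itemize}
\item[a)] The bound on the median becomes $\mu(n)\le\nu(3n)^d$.
\item[b)] In Lemma \ref{l-start} take $t_1=R_0$. By (iii), the factors $p3^{-d}$ and $p^{3dt}$ are replaced by positive constants depending on the model.
\item[c)] In Step 4 of the proof of Proposition \ref{p-crit}, the source is a node above $0$. For $\ell>R_0+2$, property (iii) shows that the hyperedges inside $B_{7\ell-1}$ join it, within the cells of $0$ and $e_1$, to every node above the nearest face of $B(10\ell e_1,4\ell)$.
\item[d)] In the last proof of Section \ref{s-completion}, the term $2\mathcal M(h)$ is replaced by the largest size of a hyperedge times the maximum of $\mathcal M(h)$ over all starting nodes.
\end{itemize}
These changes affect $r_0$, $c$ and $C$, but not $\eps$ or $\Delta$. Finally, a probability for a single node is at most $\nu$ times the average. This proves Theorems \ref{t-main} and \ref{t-arm} and Corollary \ref{c-exp} as stated.

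\end{document}
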